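\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\P{\mathbb{P}}
\def\T{\mathbb{T}}\def\cR{\mathcal{R}}\def\cU{\mathcal{U}}
\def\cX{\mathcal{X}}\def\cN{\mathcal{N}}\def\cA{\mathcal{A}}
\def\fa{\mathfrak{a}}\def\fm{\mathfrak{m}}
\def\la{\lambda}\def\La{\Lambda}\def\ga{\gamma}\def\Ga{\Gamma}
\def\ve{\varepsilon}\def\si{\sigma}\def\wt{\widetilde}
\def\tr{\operatorname{tr}}\def\Per{\operatorname{Per}}
\title{\bf Entropy and Periodic Solutions of\\ Many-Particle Painlev\'e VI}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The return map of the $n$-particle sixth Painlev\'e system along a
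non-elementary loop is shown to have entropy $n\log\la$, where $\la$ is the
stretch factor of the loop. Its measure of maximal entropy is unique,
Bernoulli and hyperbolic, and it describes the distribution of periodic
solutions. These are counted exactly, for all $n$ at once, by an infinite
product. The results come from a theorem on double affine Hecke algebras
that holds for every root system and all parameters. By contrast, the
entropy of a Garnier or regular Schlesinger system of dimension $2n>2$ along
a pseudo-Anosov braid is always smaller than $n\log\la$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Solutions of isomonodromic equations branch in a complicated way around
their fixed singularities. For the sixth Painlev\'e equation this branching
was measured by Iwasaki and Uehara \cite{IU}. Along each non-elementary loop
in
\[
Z=\P^1-\{0,1,\infty\}
\]
they found a chaotic invariant measure of entropy $\log\la$ and
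$\la^N+\la^{-N}+4$ solutions of period $N$, for an explicit number $\la>1$.
Their results were extended and refined in \cite{IU2,CL,Ca}, always through
the geometry of a cubic surface. In higher dimension the growth of the degree
of the return map was determined by Hadari \cite{Ha}, but that growth does
not determine the entropy. To our knowledge, neither the entropy nor the
number of periodic solutions has been computed for an isomonodromic system of
dimension greater than two with generic exponents. We compute both for a
family containing one system in each even dimension. We also show that the
resulting entropy formula fails for the Garnier and Schlesinger systems.

The $n$-particle sixth Painlev\'e system of Takasaki \cite{Ta} has the
Hamiltonian
\[
\sum_{j=1}^n\Big(\frac{p_j^2}{2}+\sum_{a=1}^4 g_a\,\wp(q_j+\omega_a)\Big)
+g_0\sum_{j<k}\big(\wp(q_j-q_k)+\wp(q_j+q_k)\big).
\]
Here the $\omega_a$ are the half-periods, and the time is the modulus of the
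elliptic curve, which runs over the universal cover of $Z$. The case $n=1$
is Painlev\'e VI. The system describes the isomonodromic deformations of
rank $2n$ connections on $\P^1$ with four poles and semisimple residues with
multiplicities
\begin{equation}\label{eq:type}
(n,n),\quad(n,n),\quad(n,n),\quad(n,n-1,1),
\end{equation}
and in this form it is called matrix Painlev\'e VI \cite{Ka,BCR}. Its space
of initial conditions at $z\in Z$ is the moduli space $M^{(n)}_z$ of such
connections, a manifold of dimension $2n$. By the geometric Painlev\'e
property \cite{IS}, a loop $\ga\in\pi_1(Z,z)$ defines a biholomorphic return
map $\ga_*$ of $M^{(n)}_z$. We use two notions from \cite{IU}.

\begin{definition}\label{def:chaos}
A map is {\sl chaotic} if it preserves a probability measure that (C1) has
positive entropy, (C2) is mixing, (C3) is hyperbolic of saddle type with
local product structure, and (C4) has a support in which hyperbolic periodic
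points are dense.
\end{definition}

\begin{definition}
Identify $\pi_1(Z,z)$ with the group of matrices $A\in SL_2(\Z)$,
$A\equiv I \bmod 2$, taken up to sign. A loop is {\sl non-elementary} if it
is not conjugate to a power of a simple loop around one puncture, that is,
if $|\tr A|>2$. Its {\sl stretch factor} $\la(\ga)$ is the spectral radius
of $A$. This is the number $\la(\ga)$ of \cite{IU}; see \cite{CL}.
\end{definition}

The method of \cite{IU} needs a compactification on which the action of
$\ga_*$ on cohomology can be iterated. We work instead with the double
affine Hecke algebra, whose center is the coordinate ring of the space of
monodromy data \cite{EGO,CR}. Our main tool is a basis of this algebra
adapted to two arbitrary rational slopes. It shows that the size of a point
is a strongly convex function of time along its orbit. Periodic points are
then counted by deforming the algebra to a group algebra. The count is sharp
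enough to force uniqueness and mixing of the measure of maximal entropy.

\section{Main Results}\label{sec:result}

After a rank one twist, the local monodromies of a connection of type
(\ref{eq:type}) have the eigenvalues
\[
(-u_i^{-1},\,u_i)\quad(i=1,2,3),\qquad
(-u_4^{-1},\,u_4u_0^{-2},\,u_4u_0^{2n-2}).
\]
As in \cite{CR}, we call the exponents {\sl generic} if $u_0,\dots,u_4$ are
multiplicatively independent. A point of period $N$ means a fixed point of
the $N$-th iterate.

\begin{theorem}\label{thm:chaos}
Let the exponents be generic, let $\ga$ be non-elementary, and put
$\la=\la(\ga)$. The maximal entropy of a $\ga_*$-invariant probability
measure on $M^{(n)}_z$ is $n\log\la$, and exactly one measure $\mu_\ga$
attains it. This measure has compact support, is Bernoulli, and satisfies
{\rm (C1)--(C4)}. The points of period $N$ equidistribute to $\mu_\ga$ as
$N\to\infty$.
\end{theorem}

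\begin{theorem}\label{thm:per}
Under the same assumptions there are finitely many solutions of period $N$
along $\ga$. Their number $P_{n,N}$, counted with multiplicity, is given by
\begin{equation}\label{eq:product}
1+\sum_{n\ge1}P_{n,N}\,y^n=\prod_{l\ge1}
\frac{1}{(1-\la^Ny^l)(1-\la^{-N}y^l)(1-y^l)^4}.
\end{equation}
\end{theorem}

\begin{example}
With $\tau=\la^N+\la^{-N}$ we have
\[
P_{1,N}=\tau+4,\qquad P_{2,N}=\tau^2+5\tau+13,\qquad
P_{3,N}=\tau^3+5\tau^2+17\tau+36.
\]
The first formula is that of \cite{IU}. For $n=1,2,3$, the numbers of
solutions that are single-valued along an eight-loop ($\tau=6$) are $10$,
$79$, $534$. Along a Pochhammer loop ($\tau=18$) they are $22$, $427$,
$7794$.
\end{example}

Both theorems are the type $C_n$ case of a result on arbitrary root systems.
Fix a reduced irreducible root system of rank $n$, with Weyl group $W$ and
coroot lattice $\La$, and put
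\[
\Ga=(\La\otimes\Z^2)\rtimes W.
\]
Let $H_u$ be the double affine Hecke algebra at $q=1$ with Hecke parameters
$u$; it deforms $\C[\Ga]$. The spectrum $X_u$ of its center is the
{\sl Calogero--Moser space}, a possibly singular affine variety of dimension
$2n$. Call $A\in SL_2(\Z)$ {\sl admissible} if $|\tr A|>2$ and, in type
$C_n$ ($n\ge1$), also $A\equiv I\bmod2$. Such a matrix induces an
automorphism $f$ of $X_u$. Let $\la$ be the spectral radius of $A$, and let
$\cN(A)$ be the number of $\Ga$-conjugacy classes in the coset $\Ga A$ of
$\Ga\rtimes SL_2(\Z)$.

\begin{theorem}\label{thm:main}
The following hold for every root system, every parameter $u$ and every
admissible $A$.
\begin{enumerate}
\item The points with bounded orbit form a compact set. The dynamical
degrees are $d_k(f)=\la^{\min(k,2n-k)}$ for $0\le k\le 2n$.
\item The maximal entropy is $n\log\la$, and it is attained by a unique
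measure $\mu$. This measure is Bernoulli. It has $n$ Lyapunov exponents
$\ge\frac12\log\la$ and $n$ exponents $\le-\frac12\log\la$.
\item The set $\Per_N$ of points of period $N$ has $(1+o(1))\la^{nN}$
elements and equidistributes to $\mu$. All but $o(\la^{nN})$ of its points
are hyperbolic and lie in the support of $\mu$.
\item If $X_u$ is smooth and $H_u$ is Morita equivalent to its center, then
the number of points of period $N$, counted with multiplicity, is
$\cN(A^N)$.
\end{enumerate}
\end{theorem}

When $X_u$ is singular, Lyapunov exponents are taken on an equivariant
resolution. One might now expect the entropy $n\log\la$ for every
isomonodromic system of dimension $2n$. Our last theorem rules this out.

\begin{theorem}\label{thm:garnier}
Let $\psi$ be a pseudo-Anosov map of an oriented surface $S$ of finite type,
with stretch factor $\la$. Let $Y$ be an irreducible $\psi$-invariant
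subvariety of the $SL_r(\C)$-character variety of $S$, with $\dim Y\ge r$.
Then $d_r(\psi|_Y)<\la^r$. If $\dim Y=2n$ and $n\ge r$, then every dynamical
degree of $\psi|_Y$ is smaller than $\la^n$.
\end{theorem}

\begin{remark}
Take generic exponents. The condition $n\ge r$ holds for the Garnier systems
in two or more variables. It also holds for every Schlesinger system with
regular semisimple residues at $s\ge4$ poles other than Painlev\'e VI, since
there $2n=(r-1)((s-2)r-2)$. By \cite{DS}, the entropy of these systems is
smaller than $n\log\la$. We do not determine its exact value.
\end{remark}

\begin{remark}
For $u=1$, the map $f$ is a finite quotient of a monomial map. The content of
Theorem \ref{thm:main} is that the degrees, the entropy and the count survive
arbitrary deformation. The degrees follow the pattern found by Oguiso
\cite{Og} on compact hyperk\"ahler manifolds. Formula (\ref{eq:product})
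resembles G\"ottsche's formula \cite{Go}, in keeping with the relation of
these moduli spaces to Hilbert schemes \cite{Gr}. Twisted Hochschild
homology, which we use for the count, was applied to skein modules of torus
bundles by Kinnear \cite{Kin}.
\end{remark}

In \S\ref{sec:daha} we recall the Hecke algebra as an algebra of paths. The
basis attached to two slopes is constructed in \S\ref{sec:basis} and applied
to orbits in \S\ref{sec:dyn}. Periodic points are counted in
\S\ref{sec:per}, and the ergodic properties follow in \S\ref{sec:erg}.
Theorem \ref{thm:garnier} is proved in \S\ref{sec:garnier}. In
\S\ref{sec:back} we return to the differential equation.

\section{Double Affine Hecke Algebra}\label{sec:daha}

Put $\fa=\La\otimes\R$ and $V=\fa\otimes\R^2$. The group $\Ga$ acts on $V$
by affine maps. A root $\alpha$ defines a linear map $V\to\R^2$, and the
subspaces $\alpha^{-1}(m)$ with $m\in\Z^2$ are the {\sl mirrors}. Each mirror
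has real codimension two and is fixed by a unique reflection $s\in\Ga$. Let
$V^\circ$ be the complement of the mirrors, and fix $v_0\in V^\circ$.

Let $B$ be the group of pairs $(p,g)$, where $g\in\Ga$ and $p$ is a homotopy
class of paths in $V^\circ$ from $v_0$ to $gv_0$. The product is
$(p,g)(p',g')=(p\cdot gp',gg')$. We call $g$ the {\sl label}. Take one
variable $u_s$ for each conjugacy class of reflections, and put
$\cR=\C[u_s^{\pm1}]$ and $\cU=\operatorname{Spec}\cR$. The algebra $H$ is
the quotient of $\cR[B]$ by the relations
\begin{equation}\label{eq:hecke}
T-T^{-1}=u_s-u_s^{-1},
\end{equation}
where $T$ runs over the positive half-turns around generic points of the
mirror of $s$. Its specialization at $u\in\cU$ is $H_u$, and $H_1=\C[\Ga]$.
A path between two base points identifies the corresponding algebras. The
induced identification of centers does not depend on the path.

Relation (\ref{eq:hecke}) can be read as a {\sl folding rule}. Suppose that
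paths $p_+$ and $p_-$ differ only by passing on opposite sides of the mirror
of $s$. Let $p_0$ follow their common initial part and then the $s$-image of
their common final part. Then
\begin{equation}\label{eq:fold}
(p_+,g)-(p_-,g)=\pm(u_s-u_s^{-1})\,(p_0,sg).
\end{equation}

A {\sl slope} is a primitive vector $e\in\Z^2$. It defines a projection
\[
\xi_e:V\to\fa,\qquad a\otimes b\mapsto(e\wedge b)\,a.
\]
This projection sends mirrors onto walls of the affine Weyl group
$W_{\rm aff}=\La\rtimes W$. It induces a surjection $\Ga\to W_{\rm aff}$
with kernel $\La\otimes e$. Let $\Sigma_e$ be the preimage of the open
fundamental alcove. It is convex and meets no mirror. For $v_0\in\Sigma_e$
and $\nu\in\La$, let $X_e^\nu$ be the path in $\Sigma_e$ whose label is the
translation by $\nu\otimes e$. Put $\T=\operatorname{Hom}(\La,\C^*)$.

The algebra $H$ is Cherednik's double affine Hecke algebra at $q=1$. In type
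$C_n$ it is Sahi's algebra $C^\vee C_n$, with five parameters
\cite{Ch,Sa,Et}. We need its PBW theorem and two standard consequences of
its basic representation; see \cite{Ch,Sa,Ob} and \cite[\S2]{CR}.

\begin{theorem}\label{thm:known}
Let $v_0\in\Sigma_e$. There are elements $T_0,\dots,T_n$ satisfying the
braid and quadratic relations of the Hecke algebra of $W_{\rm aff}$. The
projection of the path $T_i$ crosses the $i$-th wall of the fundamental
alcove once and meets no other wall. Moreover:
\begin{enumerate}
\item The elements $X_e^\nu T_w$, with $\nu\in\La$ and $w\in W_{\rm aff}$,
form an $\cR$-basis of $H$.
\item For $F\in\cR[\La]^W$, the element $F(X_e)$ is central.
\item There is $\delta\in\cR[\La]^W$, with nonzero specialization at every
$u$, such that
\[
H[\delta(X_e)^{-1}]\cong\cR[\T\times\T][\delta^{-1}]\rtimes W.
\]
Here $\delta$ is a function on the first factor, and $W$ acts freely where
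$\delta\ne0$.
\end{enumerate}
\end{theorem}

For $\delta$ one takes the symmetrized product of the numerators and
denominators in the basic representation, times an invariant that vanishes
where $W$ does not act freely.

Let $\cX$ be the spectrum of the center of $H$. By (2), each slope gives a
morphism $\pi_e:\cX\to\T/W$. We also write $\pi_e$ for its composition with
the natural map $X_u\to\cX$.

An admissible $A$ acts on $V$ and normalizes $\Ga$. It preserves each
$\Ga$-orbit of mirrors, because $\alpha(\La)=\Z$ except for the long roots
of $C_n$, where $\alpha(\La)=2\Z$. Thus $(p,g)\mapsto(Ap,AgA^{-1})$,
followed by a change of base point, defines an automorphism $\varphi$ of $H$.
Let $f$ be the induced automorphism of $\cX$ or of $X_u$. Since
$A\Sigma_e=\Sigma_{Ae}$,
\begin{equation}\label{eq:equiv}
\pi_e\circ f=\pi_{Ae}.
\end{equation}

\section{A Basis Attached to Two Slopes}\label{sec:basis}

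Let $v_0\in\Sigma_e$. We consider piecewise linear paths whose
$\xi_e$-projections cross the walls transversally and one at a time. Let
$H^e_k$ be the span of such paths with at most $k$ crossings. Then
$H^e_kH^e_l\subset H^e_{k+l}$. For $g\in\Ga$, let $\ell_e(g)$ be the length
of its image in $W_{\rm aff}$.

\begin{lemma}\label{lem:filt}
For each $g\in\Ga$ choose a path $E_g$ with label $g$ and exactly
$\ell_e(g)$ crossings. Then the $E_g$ with $\ell_e(g)\le k$ form an
$\cR$-basis of $H^e_k$.
\end{lemma}

\begin{proof}
A path without crossings is some $X_e^\nu$. A path with one crossing passes
through the preimage of an open face of the alcove. Parallel mirrors cut this
preimage into convex pieces, and the path is determined by its label and by
the piece it uses. If we change to an adjacent piece, the folded path in
(\ref{eq:fold}) has no crossing. So two paths with one crossing and the same
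label are congruent modulo $H^e_0$. In particular every such path, including
$T_iX_e^{\nu'}$, is congruent to the element $X_e^\nu T_i$ with the same
label.

A path with $k$ crossings is a product of $k$ paths with one crossing. Modulo
$H^e_{k-1}$ it therefore equals an element
$X_e^\nu T_{i_1}\cdots T_{i_k}$ with the same label. If the word is not
reduced, the Hecke relations put this element in $H^e_{k-1}$. By induction
and Theorem \ref{thm:known}(1), the elements $X_e^\nu T_w$ with $w$ of length
at most $k$ form a basis of $H^e_k$. Each $E_g$ equals the basis element with
label $g$ modulo $H^e_{\ell_e(g)-1}$, and the lemma follows.
\end{proof}

Now take two slopes with $m=|e\wedge e'|\ne0$. The map
$(\xi_e,\xi_{e'}):V\to\fa\times\fa$ is an isomorphism. Hence
$\Sigma_e\cap g\Sigma_{e'}$ is nonempty and convex for every $g\in\Ga$.
Choose $v_0\in\Sigma_e\cap\Sigma_{e'}$. Let $E_g$ be the path with label $g$
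that runs in $\Sigma_e$ from $v_0$ to a point
$v\in\Sigma_e\cap g\Sigma_{e'}$, and then in $g\Sigma_{e'}$ from $v$ to
$gv_0$. By convexity its class does not depend on the choices.

\begin{theorem}\label{thm:basis}
The $E_g$ with $\ell_e(g)\le k$ form a basis of $H^e_k$, and those with
$\ell_{e'}(g)\le k$ form a basis of $H^{e'}_k$. Under left multiplication by
the $X_e^\nu$ and right multiplication by the $X_{e'}^{\nu'}$, the algebra
$H$ is a free $\cR[\La\times\La]$-module of rank $|W|m^n$.
\end{theorem}

\begin{proof}
Take $v$ generic and both parts of $E_g$ straight. Under $\xi_e$, the first
part stays in one alcove. The second part crosses exactly the walls that
separate its endpoints. So $E_g$ has $\ell_e(g)$ crossings. Under $\xi_{e'}$
the two parts exchange roles, so Lemma \ref{lem:filt} applies to both slopes.
The definition of $E_g$ also gives
\[
X_e^\nu E_gX_{e'}^{\nu'}=E_{(\nu\otimes e)\,g\,(\nu'\otimes e')}.
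\]
This action of $\La\times\La$ on $\Ga$ is free and has $|W|m^n$ orbits.
\end{proof}

For $m=1$ this is a form of the usual PBW theorem. The dynamics will require
$m>1$.

\begin{lemma}\label{lem:finite}
The algebra $H$ is finite over its center, and $\cX$ is finite over
$\cU\times(\T/W)^2$. Each $X_u$ is an irreducible variety of dimension $2n$,
and $(\pi_e,\pi_{e'}):X_u\to(\T/W)^2$ is finite of degree $|W|m^n$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:basis}, $H$ is finite over the central subalgebra
$\cR[\La\times\La]^{W\times W}$. Likewise $H_u$ is finite and torsion-free of
rank $|W|^3m^n$ over $\C[\La\times\La]^{W\times W}$. This proves the
finiteness statements. It also shows that $H_u$ embeds in its localization
at $\delta$. By Theorem \ref{thm:known}(3), the center of $H_u$ is therefore
a domain, over which $H_u$ has rank $|W|^2$. Comparing ranks gives the degree.
\end{proof}

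\section{Dynamical System on Calogero--Moser Space}\label{sec:dyn}

Give $\fa$ the $W$-invariant norm $|\nu|=\sum_{\alpha>0}|\alpha(\nu)|$. For
$\nu\in\La$ this is the length of the translation by $\nu$. Put
\[
L(t)=\max_{\nu\in\fa,\ |\nu|\le1}\langle\nu,\log|t|\rangle\quad(t\in\T),
\qquad L_e=L\circ\pi_e.
\]
The next lemma says that $e\mapsto L_e(x)$ behaves like a norm. From now on
$C$ and $c$ denote positive constants that may change from line to line.

\begin{lemma}\label{lem:triangle}
Let $e,e',e''$ be slopes with $e\wedge e'\ne0$, and let $\ve>0$. Over each
compact subset of $\cU$ we have
\[
|e\wedge e'|\,L_{e''}\le(|e'\wedge e''|+\ve)\,L_e+(|e\wedge e''|+\ve)\,L_{e'}+C
\qquad\text{on }\cX.
\]
\end{lemma}

\begin{proof}
Put $m=|e\wedge e'|$, $a=|e'\wedge e''|$ and $b=|e\wedge e''|$. Join $v_0$
to a generic point of $\Sigma_{e''}$ by a fixed path. Then $X_{e''}^\nu$
consists of this path, a segment with displacement $\nu\otimes e''$, and a
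translate of the reversed path. Suppose that $F\in\C[\La]^W$ is supported in
$|\nu|\le R$, where $R$ is an integer. Then
\[
F(X_{e''})\in H^e_{bR+C}\cap H^{e'}_{aR+C},
\]
with $C$ independent of $F$ and $R$.

Choose representatives $g_i$ of the $\La\times\La$-orbits in $\Ga$, and
expand $F(X_{e''})E_{g_i}$ in the basis $X_e^\nu E_{g_j}X_{e'}^{\nu'}$. The
label $g$ of this basis element satisfies $\ell_e(g)\ge m|\nu'|-C$ and
$\ell_{e'}(g)\ge m|\nu|-C$. By Theorem \ref{thm:basis}, only terms with
\[
m|\nu|\le aR+C_0,\qquad m|\nu'|\le bR+C_0
\]
occur, where $C_0$ is independent of $F$ and $R$. Thus multiplication by
$F(X_{e''})$ is given by a matrix $M_F(u,t,t')$ of Laurent polynomials with
these degree bounds.

Let $x\in\cX$ have maximal ideal $\fm$. The space $H/\fm H$ is a nonzero
finite-dimensional $\C[\La\times\La]$-module. It has a one-dimensional
quotient, given by a point $(t,t')$ above $(\pi_e(x),\pi_{e'}(x))$. Hence
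$F(\pi_{e''}(x))$ is an eigenvalue of $M_F(u,t,t')$, and so
\begin{equation}\label{eq:eigen}
m\log|F(\pi_{e''}(x))|\le(aR+C_0)L_e(x)+(bR+C_0)L_{e'}(x)+C_F.
\end{equation}

Let $t''$ lie above $\pi_{e''}(x)$, and let $\nu\in\La$ with $|\nu|\le R$.
Then $(t'')^\nu$ is a root of $\prod_{w\in W}(y-(t'')^{w\nu})$. The $j$-th
coefficient $F_j$ of this polynomial is an invariant supported in the ball of
radius $jR$, and the roots are bounded by $2\max_j|F_j|^{1/j}$. So
$m\log|(t'')^\nu|$ is also bounded by the right side of (\ref{eq:eigen}),
with a constant depending on $R$. If $C_1$ is the covering radius of $\La$,
the maximum of $\log|(t'')^\nu|$ over these $\nu$ is at least
$(R-2C_1)L(t'')$. It remains to take $R$ large.
\end{proof}

Fix an admissible $A$ and a slope $e$, and put $e_k=A^ke$. Since
$e_{k-1}+e_{k+1}=(\tr A)e_k$, we have
\begin{equation}\label{eq:wedge}
|e_0\wedge e_N|=\frac{\la^N-\la^{-N}}{\la-\la^{-1}}\,|e_0\wedge e_1|\ne0
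\qquad(N\ge1).
\end{equation}
Put $a_k(x)=L_e(f^kx)$, which equals $L_{e_k}(x)$ by (\ref{eq:equiv}). Apply
Lemma \ref{lem:triangle} to $e_{-1},e_1,e_0$. For any $\beta$ with
$2<\beta<|\tr A|$ we obtain the basic inequality
\begin{equation}\label{eq:convex}
\beta\,a_k\le a_{k-1}+a_{k+1}+C\qquad(k\in\Z).
\end{equation}
Put $D=C/(\beta-2)$. This constant is uniform over compact subsets of $\cU$.

\begin{lemma}\label{lem:compact}
If $i\le k\le j$, then $a_k\le\max(a_i,a_j,D)$. The set $K\subset X_u$ of
points with bounded orbit is compact and carries every invariant probability
measure. Each $\Per_N$ is finite, and the fixed scheme of $f^N$ in $\cX$ is
finite over $\cU$.
\end{lemma}

\begin{proof}
The first claim is (\ref{eq:convex}) at an interior maximum. Taking suprema
in (\ref{eq:convex}) shows that a bounded sequence $(a_k)$ is bounded by $D$.
By Lemma \ref{lem:finite}, $a_0+a_1$ is proper on $X_u$. Therefore
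$K=\{x: a_k(x)\le D\text{ for all }k\}$ is compact. A point that is recurrent
in both time directions lies in $K$ by the first claim, so $K$ carries every
invariant measure.

Periodic points of $\cX$ satisfy $a_0,a_1\le D$. So the fixed scheme is
proper over $\cU$. Being affine, it is finite over $\cU$. In the same way
$\Per_N$ is a compact affine variety and hence finite.
\end{proof}

We recall dynamical degrees. Let $g$ be an automorphism of an irreducible
variety $Y\subset\C^M$ of dimension $m$. Choose a smooth projective model of
$Y$ on which the inclusion and $g^N$ extend to morphisms to $\P^M$. Let $D_0$
and $D_N$ be the corresponding pull-backs of the hyperplane at infinity; both
are nef. Then
\[
d_k(g)=\lim_{N\to\infty}(D_N^k\cdot D_0^{m-k})^{1/N}.
\]
By \cite{DS,Da}, these numbers are birational invariants and are log-concave
in $k$, with $d_0=d_m=1$. Submultiplicativity gives
\begin{equation}\label{eq:submult}
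d_k(g)^N\le C\,D_N^k\cdot D_0^{m-k},
\end{equation}
with $C$ independent of $N$. On a smooth projective model, the topological
entropy is at most $\max_k\log d_k(g)$ \cite{DS}. We also use the functorial
resolution of singularities, to which every automorphism lifts \cite{Ko}.

\begin{lemma}\label{lem:degree}
We have $d_k(f)\le\la^{\min(k,2n-k)}$. An invariant subvariety
$Y\subset X_u$ of dimension $m$ contains $O(\la^{\lfloor m/2\rfloor N})$
points of period $N$. Every invariant probability measure on $Y$ has entropy
at most $\lfloor m/2\rfloor\log\la$.
\end{lemma}

\begin{proof}
Embed $X_u$ in $\C^M$, and let $e,e'$ be a basis of $\Z^2$. By Lemma
\ref{lem:finite}, the functions $1+\log^+\|x\|$ and $1+L_e(x)+L_{e'}(x)$ are
comparable. Lemma \ref{lem:triangle}, with $e''=A^{\pm N}e$ and
$e''=A^{\pm N}e'$, gives
\[
\log^+\|f^{\pm N}x\|\le C\la^N\log^+\|x\|+C_N.
\]
On each irreducible component of $Y$, comparing pole orders gives
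$D_N\le C\la^ND_0$ and $D_0\le C\la^ND_N$. The top self-intersections of
$D_0$ and $D_N$ are degrees of components of $Y$, so they are bounded. On a
component of dimension $m'$ we conclude that
\[
D_N^k\cdot D_0^{m'-k}\le C\la^{\min(k,m'-k)N}.
\]
This bounds the dynamical degrees. It also shows that the graph of $f^N|_Y$
has degree $O(\la^{\lfloor m/2\rfloor N})$. B\'ezout's inequality then bounds
the number of its intersection points with the diagonal.

An invariant measure on $Y$ is carried by $K$. It therefore lifts to a
compactly supported invariant measure on the resolution of $Y$, of at least
the same entropy. Now apply \cite{DS} to a power of $f$ that preserves each
component.
\end{proof}

\section{Number of Periodic Points}\label{sec:per}

Let $H_\varphi$ be the bimodule $H$ with its right action twisted by
$\varphi$. Its zeroth Hochschild homology over $\cR$ is the twisted cocenter
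\[
\mathcal C=H/\operatorname{span}\{ab-b\varphi(a):a,b\in H\}.
\]
Write $HH_i(u)$ for the Hochschild homology of $H_u$ with the corresponding
coefficients. Thus $HH_0(u)$ is the fiber of $\mathcal C$ at $u$.

\begin{lemma}\label{lem:cocenter}
The $\cR$-module $\mathcal C$ is finitely generated, of generic rank
$\cN(A)$. If $HH_1(u)=0$, then $\dim HH_0(u)=\cN(A)$.
\end{lemma}

\begin{proof}
The module $\mathcal C$ is finite over the center of $H$, and it is
annihilated by $a-\varphi(a)$ for every central $a$. So it is a coherent
sheaf on the fixed scheme of $f$. By Lemma \ref{lem:compact} it is finite
over $\cR$.

The Hochschild complex consists of free $\cR$-modules. Hence
$\operatorname{Tor}_1^{\cR}(\mathcal C,\C_u)$ is a quotient of $HH_1(u)$. If
$HH_1(u)=0$, then $\mathcal C$ is free near $u$, and $\dim HH_0(u)$ is its
generic rank.

We compute this rank at $u=1$, where $H_1=\C[\Ga]$. The space $HH_i(1)$ is
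the sum, over the $\Ga$-conjugacy classes in $\Ga A$, of the $i$-th complex
homology of the centralizer. An element of $\Ga A$ acts on $V$ with linear
part $w\otimes A$, which does not have the eigenvalue $1$. So it has a unique
fixed point. Its centralizer fixes that point and is finite. Thus
$HH_1(1)=0$ and $\dim HH_0(1)=\cN(A)$.
\end{proof}

Let $\cX^\circ\subset\cX$ be the union of the $f$-translates of
$\{\delta(X_e)\ne0\}$. By Theorem \ref{thm:known}(3), it is smooth over
$\cU$, and $H/\fm H$ is a matrix algebra at each of its points. Its fiber
over $u$ is a smooth, dense, invariant open subset $X_u^\circ$ of $X_u$.

\begin{lemma}\label{lem:count}
For every $u$, the set $\Per_N\cap X_u^\circ$ has at most $\cN(A^N)$
elements. If $X_u$ is smooth and $H_u$ is Morita equivalent to its center,
then $f^N$ has exactly $\cN(A^N)$ fixed points in $X_u$, counted with
multiplicity.
\end{lemma}

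\begin{proof}
We apply Lemma \ref{lem:cocenter} to $A^N$. Isolated fixed points in a smooth
family persist under perturbation. So for the first claim we may replace $u$
by a nearby parameter at which $\dim HH_0(u)=\cN(A^N)$. The algebra $H_u$
maps equivariantly onto the product of the matrix algebras at the fixed
points in $X_u^\circ$. An automorphism of a matrix algebra is inner, so each
factor has a one-dimensional twisted cocenter. The number of factors is
therefore at most $\dim HH_0(u)$.

For the second claim, the Morita equivalence turns the twisted bimodule into
a line bundle $\mathcal L$ on the graph of $f^N$. It identifies $HH_i(u)$
with $\operatorname{Tor}_i^{X_u\times X_u}(\mathcal O_{\rm diag},\mathcal L)$.
The graph and the diagonal are smooth, have complementary dimensions, and
meet in a finite set. So $HH_1(u)=0$, and $\dim HH_0(u)$ is their
intersection number.
\end{proof}

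\begin{lemma}\label{lem:classes}
We have $\cN(A^N)=\la^{nN}+O(\la^{(n-1)N})$. In type $C_n$, the number
$\cN(A^N)$ is the coefficient of $y^n$ in the product $(\ref{eq:product})$.
\end{lemma}

\begin{proof}
An element of $\Ga A^N$ is determined by its linear part and its fixed point.
Hence its conjugacy classes correspond to the $W$-orbits of pairs
\begin{equation}\label{eq:pairs}
(v,w)\in V/(\La\otimes\Z^2)\times W,\qquad(w\otimes A^N)v=v.
\end{equation}
For each $w$ there are
$|\det(1-w\otimes A^N)|=\la^{nN}+O(\la^{(n-1)N})$ such pairs. Suppose that
$w'\ne1$ stabilizes a pair. Then $w'$ commutes with $w$, and $v$ lies in the
fixed subgroup of $w'$, which has dimension at most $2n-2$. The same
determinant on that subgroup shows that there are $O(\la^{(n-1)N})$ such
pairs. This proves the first claim.

For the second claim we may take $N=1$. First let $n=1$, so that $\Ga$ is
$\Ga_1=\Z^2\rtimes\{\pm1\}$. Let $\Omega$ be the set $(\R^2/\Z^2)/{\pm1}$
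with each of the four two-torsion points doubled. The matrix $A$ acts on
$\Omega$ and fixes these eight points. By (\ref{eq:pairs}), the
$\Ga_1$-classes in $\Ga_1A^k$ correspond $A$-equivariantly to the fixed
points of $A^k$ in $\Omega$. Their number is
\[
\tfrac12\big(|2-\tr A^k|+|2+\tr A^k|-8\big)+8=\la^k+\la^{-k}+4.
\]
With $O$ running over the finite $A$-orbits in $\Omega$, it follows that
\[
\zeta(y):=\prod_O\frac1{1-y^{|O|}}=\frac1{(1-\la y)(1-\la^{-1}y)(1-y)^4}.
\]

For general $n$ we have $\Ga=\Ga_1^n\rtimes S_n$. Each $k$-cycle of an
element of $\Ga A$ has a cycle product in $\Ga_1A^k$. Changing the starting
point of the cycle conjugates this product by an element of $\Ga_1A$. As
usual for wreath products, the cycle lengths and the cycle products up to
conjugation by $\Ga_1\rtimes\langle A\rangle$ classify the conjugacy classes.
A class is thus a multiset of pairs $(k,O)$, with $|O|$ dividing $k$, whose
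lengths $k$ add up to $n$. The generating function of these multisets is
$\prod_{l\ge1}\zeta(y^l)$.
\end{proof}

Apply Lemma \ref{lem:degree} to $X_u-X_u^\circ$. Together with the last two
lemmas, it gives for every $u$
\begin{equation}\label{eq:upper}
\#\Per_N\le\la^{nN}+O(\la^{(n-1)N}).
\end{equation}
The leading constant $1$ is essential in the next section.

\section{Ergodic Properties}\label{sec:erg}

We first use two results on a $C^\infty$ self-map of a compact manifold.
Entropy is an upper semicontinuous function of the invariant measure
\cite{Ne}. For each $\eta>0$ there is $\ve>0$ with the following property
\cite{Yo}. Fix a smooth map of a compact manifold into the phase space, and
restrict it to the preimage of any $(N,\ve)$-Bowen ball. Then its $N$-th
image has volume at most $Ce^{\eta N}$, counted with multiplicity.

Let $\wt X\to X_u$ be the functorial resolution, and let $\wt K$ be the
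preimage of $K$.

\begin{lemma}\label{lem:exist}
The maximal entropy on both $K$ and $\wt K$ is $n\log\la$, and it is attained
on $K$. We have $d_k(f)=\la^{\min(k,2n-k)}$. An ergodic measure of maximal
entropy on $K$ is carried by $X_u^\circ$, and its Lyapunov exponents satisfy
the bounds in Theorem $\ref{thm:main}(2)$.
\end{lemma}

\begin{proof}
The upper bound on entropy follows from Lemma \ref{lem:degree} and
\cite{DS}. For the lower bound, take a very general fiber $Y$ of $\pi_e$ in
$\wt X$. It is smooth of dimension $n$. By Lemma \ref{lem:finite} and
(\ref{eq:wedge}), the map $\pi_e\circ f^N:Y\to\T/W$ has degree at least
$c\la^{nN}$ for all $N\ge1$. Let $Y_N$ be the preimage of a fixed small ball
under this map. On $Y_N$, both $a_0$ and $a_N$ are bounded independently of
$N$. By Lemma \ref{lem:compact}, the images of $f^kY_N$ in $X_u$, for
$0\le k\le N$, lie in a compact set $Q$ independent of $N$. Since $\pi_e$ is
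Lipschitz on $Q$, the image of $f^NY_N$ has volume at least $c\la^{nN}$.

Embed $X_u$ in $\C^M$. Extend $f$ from a neighborhood of $Q\cup K$ in $X_u$
to a smooth self-map of the sphere $\C^M\cup\{\infty\}$. All the $Y_N$ lie in
one compact domain of $Y$. By Yomdin's estimate, the image of $Y_N$ contains
an $(N,\ve)$-separated set of at least $c\la^{nN}e^{-\eta N}$ points.
Averaging over their orbit segments, as in the proof of the variational
principle \cite[Theorem 8.6]{Wa}, gives an invariant measure on $Q$ of
entropy at least $n\log\la-\eta$. It is carried by $K$. Letting $\eta\to0$
and using semicontinuity, we obtain a measure of entropy $n\log\la$.

This forces $d_n(f)=\la^n$. Log-concavity and Lemma \ref{lem:degree} then
determine the other degrees. By Lemma \ref{lem:degree}, an ergodic measure
$\mu$ of maximal entropy gives no mass to $X_u-X_u^\circ$, so it lifts to
$\wt K$. In a smooth projective compactification of $\wt X$, its support
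avoids the indeterminacy and critical sets. De Th\'elin's theorem \cite{DT}
applies to such a measure when $h_\mu>\log d_{n\pm1}$. It gives $n$ exponents
at least $\frac12(h_\mu-\log d_{n-1})$ and $n$ exponents at most
$-\frac12(h_\mu-\log d_{n+1})$, as required.
\end{proof}

We next need two results from symbolic dynamics. The first combines Ben
Ovadia's coding \cite{BO} with Buzzi's injectivity theorem
\cite[Main Theorem and \S1.2]{Bu}. For the second see \cite{Gu} and
\cite[Chapter 7]{Ki}.

\begin{theorem}\label{thm:coding}
\begin{enumerate}
\item Consider a $C^\infty$ diffeomorphism of a closed manifold and a number
$\chi>0$. There is an injective, equivariant, H\"older continuous map $\iota$
from a countable Markov shift to the manifold, with the following properties.
Its image carries every ergodic measure that has exponents of both signs and
none in $[-\chi,\chi]$. The periodic points in its image are hyperbolic.
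\item Suppose that an irreducible countable Markov shift of period $p$ has a
measure $\nu$ of maximal entropy $h<\infty$. Then this measure is unique,
Markov and of full support. A cylinder $U$ contains $(p\,\nu(U)+o(1))e^{hN}$
points of period $N$, as $N\to\infty$ through multiples of $p$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:coding}
There is a countable Markov shift $\Sigma$ and an injective, equivariant,
H\"older map $\iota:\Sigma\to\wt K$ whose image carries the lift of every
ergodic measure of maximal entropy on $K$. The periodic points in its image
are hyperbolic.
\end{lemma}

\begin{proof}
Embed $\wt X$ properly in a Euclidean space of large dimension. On a compact
neighborhood of $\wt K$, this embedding is isotopic to its composition with
$f$. By isotopy extension, $f$ agrees there with a diffeomorphism of the
sphere. Compose that diffeomorphism with a strong contraction of the normal
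directions to $\wt X$. We obtain a diffeomorphism $\hat f$ which, near
$\wt K$, extends $f$ and at least halves the distance to $\wt X$. Its normal
exponents are at most $-\log2$. A full $\hat f$-orbit that stays near $\wt K$
lies in $\wt X$, and hence in $\wt K$.

Apply Theorem \ref{thm:coding}(1) to $\hat f$ with $\chi$ small. By Lemma
\ref{lem:exist}, the image of the coding carries the measures in question.
Choose $l$ so large that central cylinders of length $2l+1$ have images of
small diameter. Retain the words of that length whose cylinders meet
$\iota^{-1}(\wt K)$. A sequence built from retained words codes an orbit that
stays near $\wt K$, so it belongs to $\iota^{-1}(\wt K)$. Thus
$\Sigma=\iota^{-1}(\wt K)$ is a Markov shift whose letters are the retained
words.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:main}.}
Assertions (1) and (4) are contained in Lemmas \ref{lem:compact},
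\ref{lem:exist} and \ref{lem:count}.

Let $\mu_1,\dots,\mu_s$ be distinct ergodic measures of maximal entropy.
They lift to measures of maximal entropy on $\Sigma$. By Theorem
\ref{thm:coding}(2), the lifts lie on distinct irreducible components, of
periods $p_1,\dots,p_s$ say. The preimage of an open set
$U\subset X_u^\circ$ is a disjoint union of cylinders. The coding is
injective, and the resolution is an isomorphism over $X_u^\circ$. Hence
\begin{equation}\label{eq:lower}
\liminf\la^{-nN}\,\#(\Per_N\cap U)\ge\sum_jp_j\,\mu_j(U),
\end{equation}
where $N$ runs through the common multiples of the $p_j$. Take $U=X_u^\circ$
and compare with (\ref{eq:upper}). We get $\sum_jp_j\le1$. So the measure of
maximal entropy $\mu$ is unique, and it is coded by a mixing Markov chain. It
is therefore Bernoulli \cite{Sar}. With Lemma \ref{lem:exist}, this
proves (2).

Inequality (\ref{eq:lower}) now holds along all $N$, with right side
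$\mu(U)$. It holds already for the periodic points coded by the component
that carries $\mu$. These points are hyperbolic and lie in the support of
$\mu$. By (\ref{eq:upper}), they account for all but $o(\la^{nN})$ points of
$\Per_N$. The lower bound on every open set, together with the bound on the
total mass, gives weak convergence to $\mu$. This proves (3). \hfill$\Box$

\begin{remark}\label{rem:product}
On a cylinder, a Markov measure is the product of its past and future
marginals. The H\"older coding sends the two families of factors into stable
and unstable manifolds. This is the product structure in (C3). Conditions
(C1), (C2) and (C4) follow directly from Theorem \ref{thm:main}.
\end{remark}

\section{Garnier and Schlesinger Systems}\label{sec:garnier}

We keep the notation of Theorem \ref{thm:garnier}. We shall show that, up to
a small error, the growth of $\psi^N$ is controlled by the $r-1$ coefficients
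of a single characteristic polynomial. The argument is a non-Archimedean
version of the uniformity of locally constant cocycles over substitution
systems \cite{DL}. Like that result, it uses the idea of the avalanche
principle \cite{GS}.

A Markov partition for $\psi$ gives a finite connected graph $G$, a map
$G\to S$ that is onto on fundamental groups, and a graph map $g:G\to G$
covering $\psi$ up to homotopy. The transition matrix of $g$ is primitive
with spectral radius $\la$ \cite{FLP}. We may replace $\psi$ by a power. So
assume that each $g(a)$ runs over all edges, and that some oriented edge
$a_0$ occurs in $g(a_0)$. Let $\cA$ be the set of oriented edges that occur
in iterates of $a_0$. It contains each edge in at least one orientation, and
$g$ is a primitive substitution on $\cA$.

Call a word $ab$ {\sl allowed} if it occurs in some $g^k(a_0)$. Fix a closed
word $w_0$ all of whose cyclically consecutive pairs are allowed. One is
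obtained by cutting a long iterate at two occurrences of the same letter.

Using a maximal tree in $G$, we regard a representation as a family of
matrices $\rho(a)$ indexed by edges. Embed $Y$ in affine space by the traces
of all words of bounded length in the $\rho(a)^{\pm1}$. If the bound is large
enough, the trace of a word of length $l$ is a polynomial of degree at most
$l$ in these coordinates \cite{Pr}.

Consider a prime divisor on a smooth projective model of $Y$. Let $h$, $h_N$
and $p_N$ be the largest pole orders along it of, respectively, the
coordinates, their compositions with $\psi^N$, and the functions
$\tr\bigwedge^j\rho(g^Nw_0)$ with $0<j<r$. The pole order of a regular
function is taken to be zero.

\begin{lemma}\label{lem:avalanche}
There are an integer $M$ and a constant $C$, independent of the divisor, such
that $h_N,p_N\le C\la^Nh$ for all $N$, and
\[
h_N\le Cp_N+CJ^{-1}\la^Nh\qquad(N=JM,\ J\ge1).
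\]
\end{lemma}

\begin{proof}
Realize the generic character by a semisimple representation $\rho$ over a
finite extension of $\C(Y)$. Extend the absolute value of the divisor to this
field. Multiply the matrices $\rho(a)^{\pm1}$ by a scalar of absolute value
$e^{-h}$. They then generate a monoid with bounded traces. The trace form on
its span is nondegenerate, so the monoid is bounded and preserves a lattice.
In the associated ultrametric norm, $\log\|\rho(a)^{\pm1}\|\le h$.

For a matrix $Q\in SL_r$ put
\[
\si_j(Q)=\log\Big\|\bigwedge\nolimits^jQ\Big\|,\qquad
\kappa_j=2\si_j-\si_{j-1}-\si_{j+1},\qquad\si=\sum_{0<j<r}\si_j.
\]
The $\si_j$ are nonnegative and subadditive. The numbers $\kappa_j\ge0$ are
the gaps in the Cartan decomposition, and $\si$ is a positive linear
combination of them. Write $\si^{(k)}(w)=\si(\rho(g^kw))$, and similarly for
$\si_j$ and $\kappa_j$. Let $(\nu_a)$ be the positive vector of letter
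frequencies of $g$, and put
\[
s_k=\la^{-k}\sum_{a\in\cA}\nu_a\,\si^{(k)}(a).
\]
By subadditivity, $s_k$ is nonincreasing, and $s_0\le Ch$. Also
$h_N,p_N\le C\la^Ns_N$. This proves the first claim. For the second we may
assume $h>0$.

Choose $M_0$ so that each $g^{M_0}(a)$ contains all letters. Choose
$M\ge M_0$ so that, for each allowed $ab$, the word $g^{M_0}(ab)$ occurs in
the $g^M$-image of some letter. Among $k=0,M,\dots,(J-1)M$ there is one with
$s_k-s_{k+M}\le Ch/J$. This difference is a weighted sum of the defects in
subadditivity along the words $g^M(a)$. The defect of a subword is at most
that of the whole word. So, with $\eta=C\la^kh/J$, every subword $w$ of any
$g^M(a)$ satisfies
\begin{equation}\label{eq:defect}
0\le\sum_{b\text{ in }w}\si_j^{(k)}(b)-\si_j^{(k)}(w)\le\eta\qquad(0<j<r).
\end{equation}

Let $\kappa$ be the largest of the numbers $\kappa_j^{(k)}(b)$, and fix an
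index $j$ at which it is attained. Then $\la^ks_k\le C\kappa$, and so
\begin{equation}\label{eq:hN}
h_N\le C\la^{N-k}\kappa.
\end{equation}
If $\kappa\le8\eta$, this proves the lemma.

Suppose that $\kappa>8\eta$, and put $B_a=\bigwedge^j\rho(g^{k+M_0}a)$. By
(\ref{eq:defect}), the $j$-th gap of each $\rho(g^{k+M_0}a)$ is at least
$\kappa-2\eta>6\eta$. The same inequality gives, for allowed $ab$,
\[
\log\|B_a\|\ge\kappa/2-\eta,\qquad
\|B_aB_b\|\ge e^{-\eta}\|B_a\|\,\|B_b\|.
\]
Scale each $B_a$ to have norm one. It is then the sum of a rank one matrix
$v_a\otimes\theta_a$, with $\|v_a\|=\|\theta_a\|=1$, and an error of norm
less than $e^{-6\eta}$. Moreover $|\theta_a(v_b)|\ge e^{-\eta}$ for allowed
$ab$.

Expand the trace of the product of the scaled matrices along the closed word
$g^{N-k-M_0}w_0$. The main term is the product of the pairings
$\theta_a(v_b)$. A term with $i\ge1$ error factors omits at most $2i$
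pairings. Its absolute value is therefore at most $e^{2i\eta-6i\eta}$ times
that of the main term. By the ultrametric inequality, the trace has the same
absolute value as the main term. The word has length at least $c\la^{N-k}$,
so undoing the scaling gives
\[
p_N\ge c\la^{N-k}(\kappa/2-2\eta)\ge c\la^{N-k}\kappa/4.
\]
With (\ref{eq:hN}) this yields $h_N\le Cp_N$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:garnier}.}
Put $m=\dim Y$ and $N=JM$. Choose a model on which $D_0$ and $D_N$ are
defined and on which the characteristic polynomial of $\rho(g^Nw_0)$ gives a
morphism to $\P^{r-1}$. Let $E$ be the pull-back of the hyperplane at
infinity under this morphism. Then $E$ is nef and $E^r=0$. Lemma
\ref{lem:avalanche} says that
\[
D_N\le CE+CJ^{-1}\la^ND_0,\qquad E\le C\la^ND_0.
\]
Intersection numbers of nef divisors are monotone. Together with
(\ref{eq:submult}), this gives
\[
d_r^N\le C\,D_N^r\cdot D_0^{m-r}\le CJ^{-1}\la^{rN}.
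\]
For $J>C$ we obtain $d_r<\la^r$.

Now let $m=2n$ with $n\ge r$. Log-concavity gives
$d_n\le d_r^{n/r}<\la^n$. The first claim of Lemma \ref{lem:avalanche},
applied to $\psi$ and $\psi^{-1}$, gives $d_k\le\la^{\min(k,2n-k)}$ as in
Lemma \ref{lem:degree}. This is smaller than $\la^n$ for $k\ne n$.
\hfill$\Box$

\section{Back to Many-Particle Painlev\'e VI}\label{sec:back}

Take the root system of type $C_n$. Then $V^\circ/\Ga$ is the space of $n$
distinct unordered points on the four-punctured sphere
\[
S=(\R^2-\tfrac12\Z^2)/\Ga_1,
\]
and $B$ is the braid group of $S$ on $n$ strings. Choose the base
configuration with its first point near the fourth puncture, and with the
other $n-1$ points in a much smaller disc $\Delta$ around that puncture. Let
$B'$ be the group of braids of these $n-1$ points in $\Delta$. The loops of
the first point in $S-\Delta$ give a homomorphism $\pi_1(S)\to B$, whose
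image commutes with $B'$.

Given a simple $H_u$-module, consider the subspace on which the standard
half-turn generators of $B'$ act by their parameters $u_s$. This subspace is
a representation of $\pi_1(S)$. The construction is due to Etingof, Gan and
Oblomkov \cite{EGO}. Building on \cite{Ob}, Chalykh and Ryan \cite{CR} proved
the following.

\begin{theorem}\label{thm:CR}
For generic $u$, the variety $X_u$ is smooth and $H_u$ is Morita equivalent
to its center. The construction above is an isomorphism from $X_u$ onto the
$GL_{2n}(\C)$-character variety of $S$ with the local monodromies of
\S$\ref{sec:result}$.
\end{theorem}

\begin{lemma}\label{lem:conj}
For generic exponents, $\ga_*$ is biholomorphically conjugate to the
automorphism $f$ of $X_u$ defined by the matrix $A$ of $\ga$.
\end{lemma}

\begin{proof}
Generic exponents are non-resonant and force the monodromy to be irreducible.
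So the Riemann--Hilbert map \cite{IS} is a holomorphic bijection from
$M_z^{(n)}$ onto the smooth character variety, and hence a biholomorphism. By
the definition of isomonodromy, it conjugates $\ga_*$ to the action of the
mapping class of $S$ determined by $\ga$. This class is represented by the
linear map $A$. The opposite convention for the action replaces $A$ by
$A^{-1}$, which changes none of our conclusions.

Isotope $A$ to a homeomorphism of $S$ that is the identity on a punctured
disc containing $\Delta$ and the base configuration. This changes $\varphi$
by an inner automorphism and does not change $f$. Now $\varphi$ fixes $B'$
pointwise and acts on $\pi_1(S)$ by the given mapping class. So the
isomorphism of Theorem \ref{thm:CR} is equivariant.
\end{proof}

\noindent{\bf Proof of Theorems \ref{thm:chaos} and \ref{thm:per}.}
The matrix of a non-elementary loop is admissible. By Lemma \ref{lem:conj},
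Theorem \ref{thm:chaos} follows from Theorem \ref{thm:main}(1)--(3), Lemma
\ref{lem:compact} and Remark \ref{rem:product}. Theorem \ref{thm:CR} supplies
the hypothesis of Theorem \ref{thm:main}(4), so $P_{n,N}=\cN(A^N)$. Lemma
\ref{lem:classes} then gives (\ref{eq:product}). \hfill$\Box$

\end{document}
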